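\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\title[Laws with one exception and a gap for divisibility]{Laws with One Exception and a Gap Theorem for Divisibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\begin{abstract}
For every generating pair of $\Sym(n)$ or $\Alt(n)$, $n\ge7$, we construct a word of polynomial length which vanishes on all pairs of permutations except the conjugates of the given one. The construction produces short laws that stay non-trivial in a prescribed finite group. This yields lower bounds for the divisibility function of every finitely generated group: unless the group is virtually nilpotent, this function exceeds $n^{1/(C(\log\log n)^2)}$ infinitely often, and the residual finiteness growth exceeds a power of $n$ infinitely often.
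\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let us begin with two elementary computations. A non-zero integer that lies in every subgroup of $\Z$ of index at most $m$ is a multiple of ${\rm lcm}(1,\dots,m)$, so it is exponentially large. Polynomials behave differently. Put $k=10m^3$. Since $(k+1)^{m^2}<2^k$, there are distinct sets $I,J\subset\{0,\dots,k-1\}$ with
\begin{equation}\label{IJ}
|I\cap(a+q\Z)|=|J\cap(a+q\Z)|\qquad\text{for all }a\in\Z,\ 1\le q\le m.
\end{equation}
Thus $\sum_{i\in I}t^i-\sum_{j\in J}t^j$ is divisible by $t^q-1$ for all $q\le m$. It defines a non-trivial element of $\Z\wr\Z$, of length only $O(m^3)$, which dies in every quotient of order at most $m$. We will see that the exponential behaviour of the first example is confined to virtually nilpotent groups.

\begin{definition}
Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. For $\gamma\ne1$, let $D_\Gamma(\gamma)$ be the least index of a subgroup not containing $\gamma$, with value $\infty$ if no such subgroup has finite index. The \emph{divisibility function} is
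$$D_\Gamma(n):=\max\{D_\Gamma(\gamma)\mid\gamma\neq1,\ |\gamma|\le n\}.$$
Allowing only normal subgroups gives the \emph{residual finiteness growth} $D^\lhd_\Gamma(n)\ge D_\Gamma(n)$.
\end{definition}

Bou-Rabee \cite{br} showed that both functions are at most polylogarithmic if $\Gamma$ is virtually nilpotent. Bou-Rabee and McReynolds \cite{brm} proved the converse for $D^\lhd_\Gamma$ when $\Gamma$ is linear. For the free group $\F_2$, divisibility is a question about laws.

\begin{definition}
A word $w\in\F_2$ is a \emph{law} for a group $G$ if it vanishes on all of $G^2$. We write $\alpha(n)$ for the least length of a non-trivial law for $\Sym(n)$.
\end{definition}

Acting on cosets shows that $w\ne1$ is a law for $\Sym(n)$ exactly when $D_{\F_2}(w)>n$. Kozma and Thom \cite{kt}, using the diameter bound of Helfgott and Seress \cite{hs}, proved
\begin{equation}\label{old}
\alpha(n)\le\exp\left(C\log(n)^4\log\log(n)\right),
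\end{equation}
and deduced $D_{\F_2}(n)\ge\exp((\log n/(C\log\log n))^{1/4})$. (Throughout, $C$ is a large absolute constant whose value may change between occurrences.) Under Babai's conjecture for alternating groups they obtained $\alpha(n)\le n^{C\log\log n}$. That case of the conjecture is now a theorem of Buci\'c, He and Ku\v{c}er\'ak \cite{bhk}. Bradford and Thom \cite[Problem 4.2]{bt} asked for laws of polynomial length. In the other direction, $\alpha(n)\ge\frac52n-O(1)$ by \cite{bmm}.

The laws behind \eqref{old} are only known to be non-trivial in the free group. We obtain laws of polynomial length which are non-trivial at a place chosen in advance.

\begin{theorem}\label{main}
Let $n\ge7$, let $\sigma,\tau$ generate $\Sym(n)$ or $\Alt(n)$, and let $g\in\Alt(n)$. There is a word $w\in\F_2$ with
$$|w|\le n^C\qquad\text{and}\qquad w(\sigma,\tau)=g$$
which vanishes on every pair in $\Sym(n)^2$ that is not simultaneously conjugate to $(\sigma,\tau)$.
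\end{theorem}

For $g\ne1$, such a word is a law for $\Sym(n-1)$ and satisfies $D_{\F_2}(w)=n$. In particular $\alpha(n)\le n^C$ and $D_{\F_2}(n)\ge n^{1/C}$, and Theorem \ref{main} is optimal up to the value of $C$. Without the length bound, the existence of $w$ rests on an argument of P.~Hall \cite{hall}, which Kassabov--Nikolov \cite{kn} and Lubotzky \cite{lub} used to find words with few values.

Theorem \ref{main} is a case of Theorem \ref{general} below, in which $\Alt(n)$ is replaced by any finite group whose unique minimal normal subgroup is non-abelian. This lets us pass from $\F_2$ to all finitely generated groups.

\begin{theorem}\label{gap}
Let $\Gamma$ be a finitely generated group which is not virtually nilpotent.
\begin{enumerate}
\item[i)] For infinitely many $n$,
$$D_\Gamma(n)\ge\exp\left(\frac{\log(n)}{C(\log\log(n))^2}\right).$$
\item[ii)] There is $c=c(\Gamma)>0$ such that $D^\lhd_\Gamma(n)\ge n^c$ for infinitely many $n$. If $\Gamma$ is not virtually solvable, then $c$ can be taken to be absolute.
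\end{enumerate}
\end{theorem}

Together with \cite{br}, this removes linearity from the result of \cite{brm} and weakens its growth assumption.

\begin{corollary}
A finitely generated group $\Gamma$ is virtually nilpotent if and only if $D_\Gamma(n)\le\log(n)^{O(1)}$, if and only if $D_\Gamma^\lhd(n)\le n^{o(1)}$.
\end{corollary}

The proofs depend on the classification of finite simple groups. Apart from standard facts about simple groups, they use
\begin{itemize}
\item the diameter bound for $\Alt(n)$ from \cite{bhk},
\item the theorem of Liebeck and Saxl \cite{lsa} on the minimal degree of primitive groups, and
\item two results of Eberhard, Maini, Sabatini and Tracey \cite{emst} on composition factors and diameters of permutation groups.
\end{itemize}

Taking powers of random words and combining them by commutators is the strategy of \cite{kt}. Shrinking supports by commutators goes back to Bochert and appears in random form in \cite{bbs}. Xu and Regan \cite[Section 3.1]{xr} use almost invariant random words and commutators to isolate a coordinate in a product of simple groups. We have to isolate one finite quotient from exponentially many arbitrary permutation actions. To do so, we push a random word down a chain of subgroups while keeping its value in that quotient under control. Each step is allowed to fail with constant probability, so that its cost depends only on the factor being crossed.

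Some questions are left open. We do not make the exponent in Theorem \ref{main} explicit, and we prove Theorem \ref{gap} only for infinitely many $n$. We also do not remove the factor $(\log\log n)^2$ from part i). It comes solely from the known diameter bounds for classical groups, see Remark \ref{final}.

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}y^{-1}xy$. For a finite group $G$, $\diam(G)$ is the largest diameter of a connected undirected Cayley graph of $G$. For a finite simple group $S$, possibly abelian, $\mu(S)$ is the least index of a proper subgroup.

\section{Commutators and almost laws for simple groups}

The aim of this section is a short word which is not a law for a given simple group $T$, but usually vanishes on random elements of any simple group of small degree, including $T$ itself. We first adapt the nested commutator construction of \cite{hadad,km,kt}.

\begin{lemma}\label{nest}
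Let $E$ be a subgroup of a free group and $\theta\colon E\to T$ a homomorphism. Suppose that for all $x,z\in T\setminus\{1\}$ there is $y\in E$ with $|y|\le b$ and $[x,z^{\theta(y)}]\ne1$. Given $v_1,\dots,v_m\in E\setminus\ker\theta$, there is a commutator $w\in E\setminus\ker\theta$ which lies in the normal closure of each $v_i$ and satisfies
$$|w|\le4m^2(\max|v_i|+2b).$$
\end{lemma}

\begin{proof}
Repeat entries until the list has $2^j$ members, where $2\le2^j\le2m$. Split the list into pairs and replace each pair $v,v'$ by $[v,(v')^y]$, choosing $y$ so that the result is outside $\ker\theta$. This halves the list and at most quadruples $\max|v_i|+2b$. After $j$ rounds one word remains.
\end{proof}

A \emph{minimal simple group} is a non-abelian finite simple group all of whose proper subgroups are solvable. By Thompson \cite{thompson}, it is of the form ${\rm PSL}_2(q)$, ${\rm Sz}(q)$ or ${\rm PSL}_3(3)$. We also need the theorem of Liebeck and Shalev \cite{lsh}: if $\mathcal C\neq\{1\}$ is a conjugacy class of a non-abelian finite simple group $S$, then
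\begin{equation}\label{cover}
\mathcal C^k=S\qquad\text{for all }k\ge C\log|S|/\log|\mathcal C|.
\end{equation}

\begin{lemma}\label{target}
Let $T$ be a minimal simple group or an alternating group of degree at least $5$, and let $u\in T\setminus\{1\}$. Write $\|t\|$ for the least number of conjugates of $u^{\pm1}$ with product $t$.
\begin{enumerate}
\item[i)] There is an involution $t$ with $\|t\|\le C$.
\item[ii)] If $T$ has an element of order greater than $d\ge1$, then it has such an element $t$ with $\|t\|\le Cd$.
\item[iii)] For all $x,z\in T\setminus\{1\}$ there is $y$ with $\|y\|\le C$ and $[x,z^y]\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $T$ has even order, and that by simplicity some $y_0\in T$ satisfies $[x,z^{y_0}]\neq1$. In the groups on Thompson's list, every non-trivial class has at least $|T|^{1/C}$ elements. Hence $\|t\|\le C$ for all $t$ by \eqref{cover}, and the lemma follows for these groups.

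Let $T=\Alt(m)$. The commutator of $u$ with a suitable $3$-cycle is a non-trivial element of a natural copy of $\Alt(5)$ or $\Alt(6)$. So $\|\cdot\|$ is bounded on $3$-cycles, and $\|t\|\le C|{\rm supp}(t)|$ for all $t$. This gives i). For ii), use a cycle of odd length $d+1$ or $d+2$ if $m\ge d+2$. Otherwise every element has support at most $d+1$. For iii), pick a point $p$ with $xz^{y_0}(p)\ne z^{y_0}x(p)$. This inequality involves at most four values of $y_0$, and some $y\in T$ moving at most ten points takes the same values.
\end{proof}

A random element of a group is called \emph{central} if its distribution is invariant under conjugation.

\begin{lemma}\label{simple}
There is an absolute integer $C_1$ such that the following holds for every non-abelian finite simple group $S$ with $\mu(S)\le d$.
\begin{enumerate}
\item[i)] For some odd $m\le d^{C_1}$, at least $d^{-C_1}|S|$ elements satisfy $s^m=1$.
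\item[ii)] Let $s_1,\dots,s_k$ be independent central random elements of $S$, where $k\ge d^{C_1}$ and $\Prob(s_j=1)\le1/2$ for all $j$. Then $s_1\cdots s_k$ takes every value with probability at least $1/(2|S|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) In $\Alt(l)$, let $m$ be the odd one among $l-1$ and $l$. The $m$-cycles have density $2/m$. Finitely many groups can be absorbed in $C_1$, so let $S$ be of Lie type, of rank $l$ over the field with $q$ elements. Element orders in $S$ are at most $q^{Cl}$, while $\mu(S)\ge q^{l/C}$, see \cite[Sections 5.2 and 5.3]{kl}. By \cite{bps}, the elements of odd order have density at least $1/(Cl)$. Take $m$ to be the most frequent odd order.

ii) Let $\chi\ne1$ be an irreducible character and put
$$\delta(g):=(2-2|\chi(g)|/\chi(1))^{1/2}.$$
This is the normalized Hilbert--Schmidt distance from the unitary matrix representing $g$ to the unitary scalars. Hence $\delta$ is a subadditive class function. By orthogonality, some $h$ has $|\chi(h)|\le1\le\chi(1)/2$, so $\delta(h)\ge1$. Now \eqref{cover} and $\log|S|\le d^2$ give $\delta(g)\ge1/(Cd^2)$ for all $g\ne1$. Therefore
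$$\lambda_j(\chi):={\mathbb E}\chi(s_j)/\chi(1)\quad\text{satisfies}\quad|\lambda_j(\chi)|\le1-1/(Cd^4).$$
By Fourier inversion,
$$|S|\cdot\Prob(s_1\cdots s_k=g)=\sum_\chi\chi(1)\overline{\chi(g)}\prod_j\lambda_j(\chi)\ge1-|S|\left(1-\frac1{Cd^4}\right)^k,$$
which is at least $1/2$ if $C_1$ is large.
\end{proof}

\begin{proposition}\label{almost}
There is an absolute integer $C_2$ with the following property. Let $T$ and $u$ be as in Lemma \ref{target} and let $d\ge2$ be an integer. There are a word $V(x_1,\dots,x_k)$ with $k,|V|\le d^{C_2}$ and elements $t_1,\dots,t_k\in T$ such that
$$V(u^{t_1},\dots,u^{t_k})\ne1,\qquad\text{but}\qquad\Prob(V(s_1,\dots,s_k)\ne1)\le\frac1{100}$$
for independent random elements $s_j$ of a finite group $S$, in each of the following cases.
\begin{enumerate}
\item[a)] $S$ is abelian.
\item[b)] $S$ is non-abelian simple, $\mu(S)\le d$, and the $s_j$ are central.
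\item[c)] All elements of $S$ have order at most $d$, and $T$ has an element of order greater than $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a free group on infinitely many variables, and define a homomorphism $\theta$ to $T$ by sending the variables to conjugates of $u$, each conjugate being used infinitely often. By Lemma \ref{target} i) there is a product $z=x_1^{\pm1}\cdots x_l^{\pm1}$ of distinct variables such that $\theta(z)$ is an involution. Appending factors $x(x')^{-1}$ in new variables with $\theta(x)=\theta(x')$, we arrange $d^{C_1}\le l\le d^{C_1}+C$. No word in the list
$$x_1,\dots,x_l,\qquad z^m\quad(m\le d^{C_1}\text{ odd})$$
lies in $\ker\theta$. In case b), some word in the list vanishes with probability at least $d^{-C_1}/2$. This is clear if some variable vanishes with probability more than $1/2$, and otherwise it follows from the two parts of Lemma \ref{simple}.

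Join $10d^{C_1}$ such lists in disjoint sets of variables. In case b), the probability that no word vanishes is now at most $e^{-5}<1/100$. If $T$ has an element of order greater than $d$, use Lemma \ref{target} ii) to choose a word $z'$ of length at most $Cd$ whose image has order greater than $d$, and add $z',(z')^2,\dots,(z')^d$ to the list. In case c), one of these always vanishes.

Finally, apply Lemma \ref{nest} to the whole list, with $b\le C$ by Lemma \ref{target} iii). The resulting word $V$ has length at most $d^C$ and lies outside $\ker\theta$. It vanishes whenever a word of the list does. It is a commutator, which settles case a).
\end{proof}

\section{Random walks and almost invariance}

To apply Proposition \ref{almost}, we need conjugators which are random in every small action and trivial in a prescribed quotient. The entropy argument below is standard, compare \cite{kv}. We write $d_{\rm TV}$ for the total variation distance, and $\F_r$ for the free group of rank $r$.

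\begin{proposition}\label{walk}
Let $\pi\colon\F_r\to Q$ be a homomorphism such that every element of $Q$ is the image of a word of length at most $\ell$. Let $n\ge2$, $\ell,\Lambda\ge1$ and $0<\eta<1$. There is a random word $\kappa\in\ker\pi$ of length at most $(rn\ell\Lambda/\eta)^C$ such that
$$d_{\rm TV}(\rho(\kappa y),\rho(\kappa))\le\eta$$
for every homomorphism $\rho\colon\F_r\to\Sym(n)$ and every $y\in\ker\pi$ with $|y|\le\Lambda$.
\end{proposition}

\begin{proof}
Let $X$ consist of the identity, the generators and their inverses. Let $z_t$ be a product of $t$ independent uniform elements of $X$. Put $\psi=(\pi,\rho)$, let $p_t$ be the distribution of $\psi(z_t)$, and write $p_ty$ for its right translate by $\psi(y)$. Since $p_{t+1}$ is the average of the $p_tx$, we have
$$\Ent(p_{t+1})-\Ent(p_t)=\frac1{|X|}\sum_{x\in X}{\rm KL}(p_tx\,\|\,p_{t+1}),$$
where $\Ent$ is entropy and ${\rm KL}$ is relative entropy. This quantity is the mutual information between $\psi(z_{t+1})$ and the last step of the walk. Multiplying on the left by a further independent step cannot increase it. So it is non-increasing in $t$, and hence at most $h/t$, where
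$$h:=\ell\log|X|+\log(n!)\ge\log|\psi(\F_r)|.$$
Pinsker's inequality, applied to $x$ and to the identity, gives $d_{\rm TV}(p_tx,p_t)\le(2|X|h/t)^{1/2}$. By the triangle inequality,
$$d_{\rm TV}(p_ty,p_t)\le\eta\qquad\text{for }|y|\le\Lambda,\quad t:=\lceil2|X|h\Lambda^2/\eta^2\rceil.$$

For each $q\in Q$ fix a preimage $f(q)$ of length at most $\ell$, and put $\kappa:=f(\pi(z_t))^{-1}z_t$. This does not depend on $\rho$. The element $\rho(\kappa)$ is a function of $\psi(z_t)$, and for $y\in\ker\pi$ the element $\rho(\kappa y)$ is the same function of $\psi(z_ty)$. The claim follows.
\end{proof}

\section{Proof of the main result}

Let $G$ be a transitive group of degree at most $n$. Fix a chain $G=G_0>G_1>\dots>G_h$ ending in a point stabilizer, with each term maximal in the preceding one. The group $P_j$ induced by $G_{j-1}$ on $G_{j-1}/G_j$ is primitive. We call $P_1,\dots,P_h$ the \emph{primitive components} of $G$. The product of their degrees is at most $n$.

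\begin{theorem}\label{general}
Let $Q$ be a finite group with a unique minimal normal subgroup $M$, which is non-abelian. Let $\pi\colon\F_r\to Q$ be a homomorphism such that every element of $Q$ is the image of a word of length at most $\ell$. Let $n\ge2$ and $\Delta\ge1$, and let $\mathcal R$ be a set of transitive actions of $\F_r$ of degree at most $n$, through none of which $\pi$ factors. Assume one of the following.
\begin{enumerate}
\item[I)] Every normal subgroup $N$ of a primitive component of an action in $\mathcal R$ satisfies $\diam(N)\le\Delta$.
\item[II)] $M$ is an alternating group with an element of order greater than $2n^3$, and $\diam(\Alt(m)),\diam(\Sym(m))\le\Delta$ for all $m\le n$.
\end{enumerate}
Then there is $w\in\F_r$ with $|w|\le(rn\ell\Delta)^C$ such that $\pi(w)\in M\setminus\{1\}$ and $\rho(w)=1$ for all $\rho\in\mathcal R$.
\end{theorem}

We need two structure results for primitive groups, one for each case.

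\begin{theorem}[{\cite[Theorem 1.8]{emst}}]\label{pw}
If $P$ is primitive of degree $e\ge2$ and has composition factors $S_1,\dots,S_l$, listed with multiplicity, then $\prod_i\mu(S_i)<e^5$.
\end{theorem}

\begin{theorem}[Liebeck--Saxl \cite{lsa}]\label{mindeg}
Let $P$ be primitive of degree $e$. Either every non-trivial element of $P$ moves at least $e/3$ points, or $\Alt(m)^k\le P\le\Sym(m)\wr\Sym(k)$, where $m\ge5$ and $e=\binom ma^k$ for some $1\le a<m$.
\end{theorem}

In the first alternative all element orders are at most $e^3$, by an argument of Babai and Seress \cite{bs}. Indeed, let $g$ have order $o$ and let $p^a$ be a maximal prime power dividing $o$. The points moved by $g^{o/p}$ lie in cycles of $g$ of length divisible by $p^a$. Multiplying the cycle lengths over all $e$ points gives $o^{e/3}\le e^e$.

\begin{lemma}\label{chain}
Let $G$ be the image of an action in $\mathcal R$. There are subgroups $A_i\le G$, epimorphisms $\varphi_i\colon A_i\to S_i$ and integers $d_i\ge2$, for $1\le i\le s$, with the following properties.
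\begin{enumerate}
\item[i)] Each $d_i$ is a power of two, and $\prod_id_i\le n^{10}$.
\item[ii)] Put $L_0=G$ and $L_i=L_{i-1}\cap\ker\varphi_i$. Then $L_{i-1}\le A_i$ for all $i$, and $L_s$ fixes a point.
\item[iii)] Each step $i$ is of one of three types.
\begin{enumerate}
\item[a)] $S_i$ is abelian.
\item[b)] $S_i$ is non-abelian simple and $\mu(S_i)\le d_i$. Moreover, there are subgroups $N_i\le\ker\varphi_i\le A_i\le B_i\le G$ such that $[G:B_i]\le n$, $N_i$ is normal in $B_i$, and all normal subgroups of $B_i/N_i$ have diameter at most $\Delta$.
\item[c)] We are in case {\rm II)}, and all elements of $S_i$ have order at most $d_i\le2n^3$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $P_1,\dots,P_h$ in turn. For $P=P_j$, of degree $e$, we give steps leading from $G_{j-1}$ into the kernel of $G_{j-1}\to P$. This kernel lies in $G_j$, so ii) will hold. The weights $d_i$ of these steps will have product at most $e^5$. Rounding each weight up to a power of two less than doubles it, and so at most squares it. This will give i).

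In case I), pull back a composition series of $P$ to $G_{j-1}$ and let the $\varphi_i$ be the successive quotient maps. Take $d_i=\mu(S_i)$, $B_i=G_{j-1}$ and $B_i/N_i=P$, and apply Theorem \ref{pw}.

In case II), apply Theorem \ref{mindeg}. In its first alternative, use the single step $G_{j-1}\to P$, of type c) and weight $e^3$. In the second, begin with $G_{j-1}\to P/\Alt(m)^k$. This quotient embeds in $\Sym(2k)$, so its element orders are at most $4^k\le e$. The step is of type c) and weight $e$. Next, for each of the $k$ coordinates, let $B_i$ be its stabilizer in $G_{j-1}$, so that $[G:B_i]\le kn/e\le n$. The natural map $B_i\to\Sym(m)$ has image containing $\Alt(m)$. Let $N_i$ be its kernel, $A_i$ the preimage of $\Alt(m)$, and $\varphi_i$ its restriction to $A_i$. This step is of type b) and weight $m$. The product of the weights is $em^k\le e^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
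In case II), put $Q_1=T=M$. In case I), let $Q_1$ be a minimal non-solvable subgroup of $M$ and let $T$ be a simple quotient of $Q_1$. Then $T$ is a minimal simple group. In both cases put
$$K:=\ker\pi,\qquad E:=\pi^{-1}(Q_1),$$
and let $\theta\colon E\to T$ be the induced epimorphism. Every $t\in T$ has a preimage $\hat t\in E$ of length at most $\ell$.

If $\rho\in\mathcal R$, then $\pi(\ker\rho)$ is a non-trivial normal subgroup of $Q$, so it contains $M$. Hence $E\le K\ker\rho$, that is,
\begin{equation}\label{indep}
\rho(E)=\rho(K)\qquad\text{for all }\rho\in\mathcal R.
\end{equation}

Let $\kappa\in K$ be the random word of Proposition \ref{walk} for
$$\Lambda:=6n\ell\Delta,\qquad\eta:=n^{-10C_2}/100,$$
and put $\lambda:=\ell+\max|\kappa|\le(rn\ell\Delta)^C$. Call a random word $\bu\in E$ \emph{live} if $\theta(\bu)$ is a constant different from $1$. Its \emph{size} is $\max|\bu|+2\lambda$. For $\rho\in\mathcal R$ with image $G$ and a subgroup $L\le G$, let
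$$\varepsilon_L(\bu):=\max_{p\in G/L}\Prob(\rho(\bu)p\ne p).$$
Conjugating $\bu$ by an independent random word does not increase $\varepsilon_L$. We now describe two operations on live words. Neither of them depends on $\rho$.

\medskip
\emph{Reducing the error.} Let $\bu$ be live with value $u$. Choose $t\in T$ with $[u,u^t]\ne1$ and put $\bv:=[\bu_1,\bu_2^{\hat t}]$, where $\bu_1,\bu_2$ are independent copies of $\bu$. Then $\bv$ is live, and its size is at most four times that of $\bu$. We claim that
$$\varepsilon_L(\bv)\le3\varepsilon_L(\bu)^2.$$
Put $g=\rho(\bu_1)$ and $h=\rho(\bu_2^{\hat t})$. If $[g,h]$ moves $p$, then either both $g$ and $h$ move $p$, or $h$ moves $p$ and $g$ moves $hp$, or $g$ moves $p$ and $h$ moves $gp$. By independence, each of these events has probability at most $\varepsilon_L(\bu)^2$, as claimed. After $j$ repetitions we have a live word $\bu^{(j)}$, of size at most $4^j$ times that of $\bu$, with
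\begin{equation}\label{amplify}
\varepsilon_L(\bu)\le1/6\quad\Longrightarrow\quad\varepsilon_L(\bu^{(j)})\le2^{-2^j}.
\end{equation}

\medskip
\emph{Going down one step.} Let $\bu$ be live with value $u$, and let $2\le d\le n^{10}$. Take $V$ and $t_1,\dots,t_k$ from Proposition \ref{almost} and put
$$\bv:=V\big(\bu_1^{\hat t_1\kappa_1},\dots,\bu_k^{\hat t_k\kappa_k}\big),$$
where the $\bu_j$ and $\kappa_j$ are independent copies of $\bu$ and $\kappa$. Since $\theta(\kappa_j)=1$, the word $\bv$ is live. Its size is at most $d^{C_2}+1$ times that of $\bu$. We claim that for every $\rho\in\mathcal R$ and every step $i$ of Lemma \ref{chain} with $d_i=d$,
\begin{equation}\label{descend}
\varepsilon_{L_i}(\bv)\le d^{C_2}\varepsilon_{L_{i-1}}(\bu)+\frac2{100}.
\end{equation}
The properties in Lemma \ref{chain} are preserved when all the data are conjugated by an element of $G$. It is therefore enough to bound $\Prob(\rho(\bv)\notin L_i)$.

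Put $H=\rho(K)$, a normal subgroup of $G$. The elements $g_j:=\rho(\bu_j^{\hat t_j\kappa_j})$ are independent, and they lie in $H$ by \eqref{indep}. Define $s_j:=\varphi_i(g_j)$ if $g_j\in A_i$, and $s_j:=1$ otherwise. If all $g_j$ lie in $L_{i-1}$ and $V(s_1,\dots,s_k)=1$, then $\rho(\bv)\in L_i$. The first condition fails with probability at most $k\varepsilon_{L_{i-1}}(\bu)$. For steps of type a) or c), the second fails with probability at most $1/100$ by Proposition \ref{almost}.

Consider a step of type b). The group $\varphi_i(H\cap A_i)$ is normal in $S_i$. If it is trivial, then all $s_j$ are trivial and we are done. So assume that it equals $S_i$. By Schreier's lemma, $K$ is generated by words of length at most $3\ell$. Its subgroup $K\cap\rho^{-1}(B_i)$ has index at most $n$, so it is generated by words of length at most $6n\ell$. The image of this subgroup in $B_i/N_i$ is the normal subgroup $(H\cap B_i)N_i/N_i$, which has diameter at most $\Delta$. Since $N_i\le\ker\varphi_i$, it follows that for every $x\in S_i$ there is $y\in K$ with
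$$|y|\le\Lambda,\qquad\rho(y)\in A_i,\qquad\varphi_i(\rho(y))=x.$$
Replacing $\kappa_j$ by $\kappa_jy$ replaces $s_j$ by $s_j^x$. Thus $d_{\rm TV}(s_j^x,s_j)\le\eta$ by Proposition \ref{walk}. Averaging over $x$ shows that $s_j$ is within $\eta$ of a central random element. Proposition \ref{almost} now gives
$$\Prob(V(s_1,\dots,s_k)\ne1)\le1/100+k\eta\le2/100,$$
and \eqref{descend} is proved.

\medskip
\emph{Assembling the word.} Let $\mathbf d=(d_1,\dots,d_s)$ be a sequence of powers of two with $d_i\ge2$ and $\prod d_i\le n^{10}$. Their binary logarithms are positive integers with sum at most $10\log_2n$, so there are at most $n^{10}$ such sequences. Let $\mathcal R_{\mathbf d}$ be the set of actions in $\mathcal R$ for which Lemma \ref{chain} yields $\mathbf d$.

Start from the constant word $\hat t$, for some $t\ne1$. It is live and has $\varepsilon_{L_0}=0$. For $i=1,\dots,s$, first apply \eqref{amplify} with the least $j$ such that $2^{-2^j}\le d_i^{-C_2}/100$, and then apply \eqref{descend} with $d=d_i$. By induction, the word obtained after round $i$ has $\varepsilon_{L_i}\le3/100<1/6$ for every action in $\mathcal R_{\mathbf d}$. Round $i$ multiplies the size by at most $d_i^C$. We end with a live word of size at most $\lambda n^C$.

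We may assume that each action is on a set $\{1,\dots,n'\}$ with $n'\le n$. Then there are at most $n^2(n!)^r\le2^{2rn^2}$ pairs consisting of an action and one of its points. Apply \eqref{amplify} once more, with the least $j$ such that $2^j>2rn^2$. Every point is fixed by a conjugate of $L_s$. So with positive probability the resulting word fixes every point of every action in $\mathcal R_{\mathbf d}$. Choose such an outcome $w_{\mathbf d}$. It lies in $E\setminus\ker\theta$ and has length at most $\lambda(rn)^C$.

Finally, apply Lemma \ref{nest} to the words $w_{\mathbf d}$, with $b=\ell$. The resulting word has all the required properties.
\end{proof}

For Theorem \ref{main} we also need the following result, which we quote in the form given in \cite[Theorem A.17]{xr}.

\begin{theorem}[Buci\'c--He--Ku\v{c}er\'ak \cite{bhk}]\label{alt}
For all $m\ge3$ we have $\diam(\Alt(m))\le m^C$.
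\end{theorem}

By Schreier's lemma, the same kind of bound holds for $\Sym(m)$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi\colon\F_2\to Q=\langle\sigma,\tau\rangle$ be evaluation at $(\sigma,\tau)$, so that $M=\Alt(n)$. Let $\mathcal R$ consist of all transitive actions of degree at most $n$ through which $\pi$ does not factor. For large $n$, a product of four disjoint cycles of distinct prime lengths in $[n/8,n/4]$ is an element of $M$ of order greater than $2n^3$. So case II) of Theorem \ref{general} applies, with $\ell,\Delta\le n^C$ by Theorem \ref{alt}. For the finitely many remaining $n$ we use case I) and enlarge $C$.

We obtain a word $w_0$ of length at most $n^C$ which is trivial in every action in $\mathcal R$, with $\pi(w_0)\in\Alt(n)\setminus\{1\}$. By \eqref{cover}, $g$ is a product of at most $Cn\log n$ conjugates of $\pi(w_0)$. Lift the conjugators to words of length at most $\ell$ and let $w$ be the corresponding product of conjugates of $w_0$. Then $|w|\le n^C$ and $w(\sigma,\tau)=g$.

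Suppose that $w(\sigma',\tau')\ne1$. Then $\pi$ factors through the action of $G=\langle\sigma',\tau'\rangle$ on one of its orbits. Since $|Q|\ge n!/2$, that orbit has $n$ points and $G\ge\Alt(n)$. Proper quotients of $G$ have order at most two, so $\sigma'\mapsto\sigma$, $\tau'\mapsto\tau$ defines an automorphism of $G=Q$. As $n\ge7$, it is conjugation by an element of $\Sym(n)$.
\end{proof}

\section{Divisibility in finitely generated groups}

Let $\Delta(n)$ be the largest value of $\diam(G)$ over transitive groups of degree at most $n$. By \cite[Corollary 1.5]{emst}, such a group satisfies
\begin{equation}\label{trans}
\diam(G)\le Cn^{32+7\vartheta},
\end{equation}
whenever $\vartheta\ge1$ and $\diam(S)\le\mu(S)^\vartheta$ for all non-abelian composition factors $S$ of $G$. Alternating factors need only $\vartheta\le C$ by Theorem \ref{alt}. So do exceptional and sporadic ones, since they satisfy $|S|\le\mu(S)^C$. A classical factor of dimension $d$ over the field with $q$ elements has $q^{d/C}\le\mu(S)\le n$, and $\diam(S)\le q^{Cd\log(d)^2}$ by \cite{hmpq}. Hence, for large $n$,
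\begin{equation}\label{Delta}
\Delta(n)\le n^{C(\log\log n)^2}.
\end{equation}

\begin{lemma}\label{solv}
A solvable transitive group $G$ of degree at most $n$ has derived length at most $5\log_2n$, exponent at most $n^5$ and diameter at most $Cn^{39}$.
\end{lemma}

\begin{proof}
The group $G$ embeds in the iterated wreath product of its primitive components. By Theorem \ref{pw}, the composition factors of these components have prime orders $p_1,\dots,p_s$ with $\prod p_i\le n^5$. So $G$ has derived length at most $s\le5\log_2n$ and exponent dividing $\prod p_i$. The last claim is \eqref{trans}.
\end{proof}

As in the work on Grigorchuk's gap conjecture in \cite{emst}, we treat non-abelian chief factors and solvable quotients separately.

\begin{proof}[Proof of Theorem \ref{gap}]
We may assume that $\Gamma$ is residually finite, since otherwise both functions are eventually infinite. Write $\Gamma$ as a quotient of $\F_r$. Call a finite quotient of $\Gamma$ \emph{special} if it has a unique minimal normal subgroup and this subgroup is non-abelian.

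\medskip
\emph{Case 1: There are special quotients of unbounded order.} Let $Q$ be one of them. Let $N$ be the least degree of a transitive action of $\Gamma$ through which $\Gamma\to Q$ factors. Since $|Q|\le N!$, the numbers $N$ obtained in this way are unbounded. Moreover, $\diam(Q)\le\Delta(N)$.

Apply Theorem \ref{general} to the transitive actions of $\Gamma$ of degree less than $N$, viewed as actions of $\F_r$. Non-trivial normal subgroups of primitive groups are transitive, so I) holds with $\Delta=\Delta(N)$. The image $\gamma\in\Gamma$ of the resulting word is non-trivial, because it is non-trivial in $Q$. Thus
\begin{equation}\label{case1}
D_\Gamma(\gamma)\ge N,\qquad|\gamma|\le(rN\Delta(N))^C.
\end{equation}
By \eqref{Delta}, $|\gamma|\le n:=\lfloor N^{C(\log\log N)^2}\rfloor$ for large $N$. As $n\ge N$, we get $\log N\ge\log n/(C(\log\log n)^2)$, which is i).

For ii), apply Theorem \ref{general} instead to the regular actions of the quotients of $\Gamma$ of order less than $|Q|$. Their primitive components also have order less than $|Q|$, so we can take $\ell=\Delta=|Q|$. We obtain $\gamma\ne1$ with $D_\Gamma^\lhd(\gamma)\ge|Q|$ and $|\gamma|\le(r|Q|)^C$. This gives ii) with an absolute exponent.

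\medskip
Suppose from now on that the special quotients have bounded order. Then they have only finitely many kernels, and the intersection $\Gamma_0$ of these kernels has finite index. We claim that all finite quotients of $\Gamma_0$ are solvable. Otherwise, the image of $\Gamma_0$ in some finite quotient $G$ of $\Gamma$ is non-solvable. It then contains a normal subgroup $A$ of $G$ such that $A/B$ is a non-abelian chief factor of $G$ for some $B$. But $G/C_G(A/B)$ is a special quotient in which $\Gamma_0$ has non-trivial image, a contradiction.

For $\gamma\in\Gamma_0\setminus\{1\}$ we have $D_\Gamma(\gamma)\ge D_{\Gamma_0}(\gamma)$, and the length of $\gamma$ in $\Gamma$ is at most a constant times its length in $\Gamma_0$. So we may replace $\Gamma$ by $\Gamma_0$. In the two remaining cases we show that $D_\Gamma(n)\ge n^c$ infinitely often, which implies both i) and ii).

\medskip
\emph{Case 2: All finite quotients of $\Gamma$ are solvable, but $\Gamma$ is not.} For $k\ge1$, the derived subgroup $\Gamma^{(k)}$ is non-trivial. Choose a subgroup of least index $N$ which does not contain it, and let $G$ be the group induced on its cosets. Then $G^{(k)}\ne1$, so $k\le5\log_2N$ by Lemma \ref{solv}. In particular $N\to\infty$ as $k\to\infty$.

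The group $G^{(k)}$ is generated by the values of the $k$-th derived word, which has $2^k$ variables and length $4^k$. Take a non-trivial value and lift its arguments to elements of $\Gamma$ of length at most $\diam(G)$. We obtain $\gamma\in\Gamma^{(k)}\setminus\{1\}$ with
$$D_\Gamma(\gamma)\ge N,\qquad|\gamma|\le4^k\cdot CN^{39}\le CN^{49}.$$

\medskip
\emph{Case 3: $\Gamma$ is solvable, of derived length $l$.} Since $\Gamma$ is not virtually nilpotent, a theorem of Rosenblatt \cite{ros} gives elements $x_0,y_0$ which freely generate a free semigroup. We return to the computation from the introduction. A similar comparison is used in \cite[Section 4.2]{xr}.

Given $N$, take $I,J$ as in \eqref{IJ} for $m=N^5$ and $k=10m^3$. Let $U_I(x,y)=z_0\cdots z_{k-1}$, where $z_j=y$ if $j\in I$ and $z_j=x$ otherwise, and define $U_J$ likewise. Put
$$x_{i+1}:=U_I(x_i,y_i),\qquad y_{i+1}:=U_J(x_i,y_i).$$
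By induction, $x_i$ and $y_i$ are distinct positive words of length $k^i$ in $x_0,y_0$. Hence $\gamma:=x_ly_l^{-1}\ne1$.

Let $G$ be the image of a transitive action of $\Gamma$ of degree at most $N$. We show by induction that $x_i$ and $y_i$ agree in $G/G^{(i)}$, the case $i=0$ being trivial. In $G/G^{(i+1)}$, write $y_i=ax_i$, where $a$ lies in the abelian normal subgroup $G^{(i)}/G^{(i+1)}$. Then
$$x_{i+1}=\Big(\prod_{j\in I}x_i^jax_i^{-j}\Big)x_i^k,\qquad y_{i+1}=\Big(\prod_{j\in J}x_i^jax_i^{-j}\Big)x_i^k.$$
The factors in the brackets commute. They depend only on $j$ modulo the order of $x_i$ in $G$, which is at most $m$ by Lemma \ref{solv}. So the two expressions agree by \eqref{IJ}. It follows that $\gamma$ is trivial in $G$. Thus $D_\Gamma(\gamma)>N$, while $|\gamma|=O_\Gamma(N^{15l})$. This is the only case in which the exponent depends on $\Gamma$.
\end{proof}

\begin{remark}\label{final}
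The factor $(\log\log n)^2$ enters only when \eqref{Delta} is inserted in \eqref{case1}. Suppose that classical simple groups of dimension $d$ over the field with $q$ elements have diameter at most $q^{Cd}$, which is far less than Babai's conjecture asserts. Then $\Delta(n)\le n^C$, and the proof gives $D_\Gamma(n)\ge n^{c(\Gamma)}$ infinitely often for every $\Gamma$ as in Theorem \ref{gap}. Since $D_{\F_2}(n)\le n+1$, no superpolynomial lower bound can hold in this generality.
\end{remark}

\end{document}
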